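# Constant mean curvature time or collision: Mess's theorem for spacetimes with particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider maximal globally hyperbolic, spatially compact, flat or anti-de Sitter (2+1)-spacetimes with particles of arbitrary cone angles in (0,2π) and negative singular Euler characteristic. We prove that such a spacetime is foliated by constant mean curvature Cauchy surfaces if and only if its particles do not collide. In the flat case it is then complete in one time direction. Collisions occur only for a null set of holonomies, and never when any two angles sum to less than 2π. In the latter case we obtain a full classification. For angles less than π we deduce that a convex Cauchy surface always exists. This proves a conjecture of Bonsante and Seppi and answers a question of Bonsante and Schlenker.

## 1. Introduction

### Setting

Fix κ ∈ {0,−1}. Let (C_θ,h) be the complete cone of curvature κ and angle θ, and let r be the distance to its tip. The model of a particle is

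X_θ = ℝ × C_θ, with metric Ω(τ)²(−dτ² + h),

where Ω = 1 if κ = 0 and Ω = 1/cosh τ if κ = −1. The space X_{2π} is Minkowski space or an open part of anti-de Sitter (AdS) space.

Throughout, M is an oriented, time-oriented, maximal globally hyperbolic spacetime locally modelled on these spaces. Its Cauchy surfaces are homeomorphic to a closed connected surface S of genus g. Its singular set P consists of n ≥ 1 *particles*, with angles θ_i ∈ (0,2π) and *masses* m_i = 2π − θ_i. We always assume

χ_θ := χ(S) − (m_1 + … + m_n)/2π < 0.

This is automatic if g ≥ 1.

### Previous results

Without particles, Mess [Me] classified these spacetimes. They have constant mean curvature (CMC) foliations [AMT, BBZ], which identify the moduli space with the cotangent bundle of Teichmüller space [Mo]. Brunswic [Br1] developed the causal theory of flat spacetimes with particles and BTZ lines, and later classified those with only BTZ lines [Br2].

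With massive particles, the known classification and foliation theorems assume that a special Cauchy surface exists.

- Bonsante–Schlenker [BSc] classify AdS spacetimes with angles less than π that contain a locally convex Cauchy surface.
- Bonsante–Seppi [BSe] classify flat spacetimes that contain a uniformly convex Cauchy surface.
- Krasnov–Schlenker [KS] parametrize the AdS spacetimes with angles less than π that contain a maximal surface.
- Toulisse [To], Chen–Schlenker [CS] and Chen–Tamburelli [CT] construct maximal surfaces and foliations. They assume convexity and angles less than π.

Bonsante and Seppi conjectured that convexity is automatic in the flat case when the angles are less than π [BSe, Introduction]. The same question for AdS is raised in [BSc, §2] and [CT, §2]. For larger angles convexity can fail [BSe], and I know of no earlier general structure theorem.

### New results

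For a spacelike surface with future unit normal N, put B = ∇N and H = tr B. A Cauchy surface is *regular* if it is smooth and spacelike off P, its mean curvature H extends continuously to P, and near each particle it is a graph τ = u with

|∇^k u| = O(r^{1+β−k}) for k = 1,2,3 and some β ∈ (0,1). (1)

Let d be the time separation. Write d(A,A′) for its supremum over A × A′, and put gap(Σ,Σ′) = max{d(Σ,Σ′), d(Σ′,Σ)}. We identify Cauchy surfaces with each other along a timelike flow tangent to P.

**Definition.** A *collision* is a sequence of regular Cauchy surfaces Σ_k and closed discs D_k ⊂ Σ_k such that:

- the mean curvatures are uniformly bounded, and gap(Σ_k,Σ_m) → 0 as k,m → ∞;
- the discs are isotopic relative to P and meet the same set of at least two particles;
- the diameter of D_k in Σ_k tends to 0.

Thus a fixed group of particles shrinks to a point in finite proper time.

Let G = SO₀(2,1). The identity component of the isometry group is the tangent group TG for Minkowski space and G × G for AdS. Define the *spin* of an element of TG as the differential of the trace evaluated on it. Define the spin of (g₁,g₂) ∈ G × G as tr g₁ − tr g₂. Spin is continuous and conjugation invariant, and it vanishes on isometries with a fixed point.

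**Theorem.** *Exactly one of the following holds.*

**(I)** *After reversing time if necessary, M contains a unique regular Cauchy surface Σ_λ with H = λ, for every λ > 0 if κ = 0 and every λ ∈ ℝ if κ = −1. These surfaces partition M, and −λ is a continuous time function. If κ = 0, then M is future complete: every particle has infinite future proper time, and every future causal geodesic is complete unless it runs into a particle.*

**(II)** *M has a collision.*

*In a collision, the particles meeting D_k have total mass at most 2π. The collision can be chosen so that the holonomy of ∂D_k has zero spin.*

Call a flat M *expanding* if (I) holds without reversing time.

**Corollary A (classification).** *Suppose θ_i + θ_j < 2π for all i ≠ j. Then (I) always holds. Marked AdS spacetimes, and marked expanding flat spacetimes, are each in bijection with the cotangent bundle of the Teichmüller space 𝒯_{g,n}.*

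**Corollary B (convexity).** *If all θ_i < π, then M contains a Cauchy surface orthogonal to the particles whose principal curvatures have the same sign and are bounded away from 0 and ∞.*

So for angles less than π, the convexity hypothesis can be removed from the flat and AdS results quoted above.

**Corollary C (generic spacetimes).** *For arbitrary angles, the holonomy of M lies in a real-analytic manifold ℛ of representations, defined in §7. Alternative (I) holds whenever the holonomy avoids a certain countable union of nowhere dense analytic subsets of ℛ.*

Alternative (II) does occur. Take the Minkowski cone over a compact hyperbolic triangle. Cut it by the plane through a point c₁ on one edge and points c₂, c₃ on the other two edges, at equal height close to the apex. Discard the piece containing the apex, and double the open slab between the heights of c₂ and c₁ along its faces. The resulting spacetime has χ_θ < 0. The particles c₂c₁ and c₃c₁ meet other particles at both ends, so they cannot be extended. Hence (I) fails for the maximal extension.

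We do not treat BTZ lines, de Sitter spacetimes, or the case χ_θ ≥ 0.

**Method.** Earlier proofs use convexity to keep surfaces away from the boundary of M. We show instead that a surface of bounded mean curvature has a collar in M whose thickness is controlled by the distance between its particles. This lets us deform the mean curvature until it is constant or particles collide.

## 2. Preliminaries

We use the following standard facts. See [Br1, §2], [BBS] and [BSc, §2] for causality and maximal extensions with particles.

- M is causal, and J⁺(K) ∩ J⁻(K′) is compact for compact K, K′. By the usual limit curve argument, d is finite, continuous and realized by maximal curves.
- (*Maximality.*) If a globally hyperbolic spacetime with particles shares a neighbourhood of a Cauchy surface with M, this identification extends to an embedding into M.

A maximal curve of positive length with one endpoint off P does not meet P in its interior. Indeed, consider the first such meeting, and two nearby points on either side of it. They lie in a convex wedge of angle at most θ/2 < π around the axis, and the straight segment in this wedge is longer. Likewise, shortest paths on a regular surface do not pass through P.

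In AdS this gives d ≤ π, by conjugate points. So in both geometries a neighbourhood of a whole particle embeds in X_θ.

**A time function.** Use (τ, re^{2πiϑ/θ}) as smooth coordinates near a particle, where ϑ ∈ ℝ/θℤ is the angle. The closed convex hull of the causal cone field has the same causal curves, since a Lipschitz curve is tangent to the axis at almost every time it spends there. By [BeSu, Theorem 3], a globally hyperbolic closed cone field admits a smooth function T whose differential is positive on the cones and whose levels are Cauchy surfaces. Here T: M → ℝ is proper.

Near each particle, replace T(τ,x) by T(τ,0) + η·(T(τ,x) − T(τ,0)). Here η is a logarithmic cutoff, equal to 0 near the axis and to 1 outside a thin neighbourhood, with r|dη| small. The differential stays positive on the cones. So we may assume that **T depends only on τ near each particle**. Put S₀ = {T = 0}.

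**Area.** The Gauss equation gives K = κ − det B ≥ κ − H²/4. By (1), the Gauss–Bonnet formula ∫K = 2πχ_θ holds on regular surfaces. Hence, if |H| ≤ H₀,

(H₀²/4 − κ) · Area(Σ) ≥ 2π|χ_θ|. (2)

The letters c and C denote small and large positive constants. The *slope* of a graph τ = u is |∇u|, measured with h.

## 3. Prescribing the mean curvature in a compact slab

**Lemma 1.** *Let u be defined near the tip of C_θ, with θ < 2π. Suppose u is smooth off the tip, sup|∇u| < 1, and the mean curvature of its graph is a smooth function of τ. Then (1) holds.*

*Proof.* We use the Morrey–Nirenberg argument. The equation is

ΩH = div(∇u/√(1−|∇u|²)) + 2Ω′/(Ω√(1−|∇u|²)). (3)

It has the form a^{ij}∇_{ij}u = O(1) and is uniformly elliptic. In dimension two this implies c|∇²u|² ≤ C − 2 det ∇²u. The field Y = (Δu)∇u − ∇²u(∇u) satisfies div Y = 2 det ∇²u − κ|∇u|². Therefore

c|∇²u|² ≤ C − div Y, with |Y| ≤ |∇u||∇²u|.

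Multiply by η², where η is a logarithmic cutoff at the tip. Since ∇u is bounded and the Dirichlet energy of η is arbitrarily small, E(s) = ∫_{r<s}|∇²u|² is finite. The same cutoff then shows that the tip contributes no boundary term, so

E(s) ≤ Cs² + C∫_{r=s}|∇u||∇²u|.

Parallel transport around {r = s} is a rotation by θ + o(1), which stays away from the identity. Hence max_{r=s}|∇u| ≤ C∫_{r=s}|∇²u|, and so max_{r=s}|∇u|² ≤ CsE′(s). It follows that E ≤ Cs² + CsE′, and thus E(s) = O(s^{2β}) for some β ∈ (0,1).

Integrating the bound on max|∇u|² shows that u oscillates by O(s^{1+β}) on {s < r < 2s}. On these annuli, apply the interior C^{1,α} estimate in two variables [GT, Theorem 12.4] and then Schauder estimates. This gives (1). ∎

**Lemma 2.** *Let f be a smooth function of T, and let a < b. Suppose that H > f on {T = a} and H < f on {T = b}. Then there is a regular Cauchy surface with H = f.*

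*Proof.* As in [To], we smooth the cones. Over a slightly larger slab, replace h on {r < ε} by a smooth rotationally symmetric cap h_ε of curvature K_ε ≥ κ. The mean curvature of the levels of T is unchanged, and

Ric = 2κ⟨ , ⟩ + (K_ε − κ)h_ε.

In a smooth globally hyperbolic spacetime, two compact barriers as in the statement enclose a smooth spacelike graph with H = f [Ge]. We bound its tilt independently of ε, following [Ba, Ge].

Let Z be the future unit normal to the levels of T, and put v = −⟨N,Z⟩. In the caps, the covariant derivatives of Z and T are expressed through Z, the metric and functions of τ. So they are bounded independently of ε. The Codazzi equation gives

Δv = |B|²v − Ric(Z^⊤,N) − Z^⊤(f) + O(v²|B| + v³).

The unbounded curvature term has the good sign, since −Ric(Z^⊤,N) = (K_ε − κ) v h_ε(N,N) ≥ 0. Let k be the largest absolute value of a principal curvature. We obtain

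Δv ≥ |B|²v − C(v²|B| + v³), |∇v| ≤ kv + Cv², |B|² ≥ 2k² − Ck.

On the surface we also have |ΔT| ≤ Cv² and |∇T|² ≥ c(v² − 1).

Let L be a large constant. At a maximum of log v + LT, we have L|∇T| = |∇v|/v ≤ k + Cv. Hence, at that point,

0 ≥ Δv/v − L²|∇T|² + LΔT ≥ ½L²|∇T|² − C(1+L)v².

For large L this forces v ≤ 2 there. So v is bounded independently of ε.

A subsequence of the graphs converges, smoothly off P, to a uniformly spacelike graph with H = f. Causal curves cross it only from past to future, so it is a Cauchy surface. It is regular by Lemma 1. ∎

**Lemma 3 (comparison).** *Let Σ, Σ′ be regular, with mean curvatures H, H′, and suppose δ = d(Σ,Σ′) > 0. There are x ∈ Σ and y ∈ Σ′ with d(x,y) = δ such that, for every real α,*

α²H′(y) − H(x) ≤ 2(α−1)²/δ + (2/3)κδ(1 + α + α²). (4)

*In particular, H′(y) − H(x) ≤ 2κδ.*

*Proof.* Choose functions ψ on Σ and ψ′ on Σ′ that are smooth off P and equal r near P. Their gradients are bounded. Their Laplacians are bounded below, because Δr = (1 + o(1))/r by (1). For small ε > 0, maximize d(x,y) + εψ(x) + εψ′(y).

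Neither endpoint lies on P. Suppose x did, and move it radially along Σ in the spatial direction of a maximal curve from x to y. If that curve starts along the particle, use any direction. Since Σ is orthogonal to the particle, d does not decrease to first order, while εψ increases to first order. This contradicts maximality. The same argument applies to y.

So x and y are joined by a maximal geodesic in M∖P. By the first variation, its unit tangent is within O(ε) of the normal at each end. Choose orthonormal frames e_i at x and e′_i at y, tangent to the surfaces, that agree up to O(ε) under parallel transport.

Move the endpoints along geodesics of the surfaces with velocities e_i and αe′_i, and interpolate linearly along the segment. Put φ(s) = 1 + (α−1)s/δ. Summing the second variations over i = 1,2 gives

α²H′(y) − H(x) − 2∫₀^δ (φ′² + κφ²) ds ≤ O(ε).

Let ε → 0 along a subsequence on which the endpoints converge. ∎

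## 4. Surfaces of bounded mean curvature

In this section Σ is regular and |H| ≤ H₀. Constants depend only on S, the angles and H₀. Distances (written dist) and balls are intrinsic to Σ. Let σ = σ(Σ) be the minimum of 1 and the distances between distinct points of Σ ∩ P.

**Lemma 4 (small discs).** *There are constants s₀ > 0 and A > 1 with the following property. For p ∈ Σ ∩ P and 0 < s ≤ s₀, there is a closed disc D with*

Ball(p,s) ⊂ D ⊂ Ball(p,As), length(∂D) ≤ As, dist(∂D,P) ≥ s,

*whose particles have total mass at most 2π.*

*Proof.* Since K ≥ −C and shortest paths avoid P, Bishop's comparison shows that balls of radius t ≤ 1 have area at most Ct². By (2), some point of Σ is at distance at least c from p.

Using (1), round off the cone points in arbitrarily small discs. The total curvature of each modified disc tends to m_i, and its negative part tends to 0. We work in the resulting smooth metric.

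Let L(t) be the boundary length of the ball U_t of radius t about p. For almost every t < c this boundary is a finite union of piecewise smooth circles. The Fiala–Hartman inequality [BC, §2.1] states that

L(b) − L(a) ≤ ∫_a^b (2πχ(U_t) − ∫_{U_t}K) dt.

The negative curvature in U_t has total size at most Ct² + o(1). In particular L(t) ≤ 7t for small t.

Choose 0 < η < min m_i such that no sum of masses lies in (2π, 2π+η], and then choose Q large. For some j ∈ {0,…,n−1}, no particle is at a distance in [Q^j s, Q^{j+1}s) from p. Take a = 3Q^j s and b = Q^{j+1}s/3. Since L(b) ≥ 0, a positive measure set of t ∈ [a,b] satisfies

2πχ(U_t) − ∫_{U_t}K ≥ −7a/(b−a) ≥ −η/2.

If s₀ is small, this gives 2πχ(U_t) ≥ mass(U_t) − η > 0. So U_t is a disc, and its mass is at most 2π. Its boundary lies outside the modified discs, and we take D to be its closure. ∎

A *chart of radius R* at x ∈ Σ consists of two things. The first is a spacelike graph τ = u over {r < R} ⊂ C_θ, with u = 0 and ∇u = 0 at the centre. The second is a local isometry from a neighbourhood of this graph to M, taking the graph into Σ and the centre to x. Here θ = 2π if x ∉ P. Charts need not be injective.

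**Lemma 5 (uniform charts).** *Every x ∈ Σ∖P has a chart of radius c·min{1, dist(x,P)} and slope at most ½. Every p ∈ Σ ∩ P has a chart of radius cσ and slope at most ½.*

*Proof.* **Existence of charts.** Develop Σ into the model. Since Ω ≤ 1, projection to C_θ does not decrease the length of spacelike curves. So a radial segment of length R lifts to a curve of length at most R, along which |τ| ≤ R. Lifting can fail only if the curve reaches P. Thus x ∉ P has a chart of radius ℓ₀(x) = min{1, dist(x,P)}.

For p ∈ P, Lemma 4 gives a disc D ⊃ Ball(p,cσ) containing no other particle. The holonomy of D∖{p} is generated by one rotation, so the distance from the developed point to its axis is a well-defined function on D. Along a lifted ray this function stays away from 0 once the ray has left p. So the ray cannot return to p, and p has a chart of radius cσ.

**A Liouville property.** Consider an entire spacelike graph with H = 0 over the flat cone C_θ, θ ≤ 2π. Suppose that u and ∇u tend to 0 at the tip, and that the slope is at most ½ on {r ≤ 1}. We claim u = 0. For θ = 2π this is Calabi's theorem.

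Put z = r² − u² and v = −⟨N,∂_τ⟩. The function z is positive off the tip. It is proper, since |u| ≤ r − ½ for r ≥ 1. On the graph,

Δz = 4, |∇z|² ≥ 4z, Δ(1/v) = −|B|²/v³.

So log z and 1/v are superharmonic. Apply the minimum principle to 1/v + ε log(z/η) on {z ≥ η}. Letting ε → 0 and then η → 0 gives 1/v ≥ 1, which proves the claim.

**The slope bound off P.** Let R(x) ≤ ℓ₀(x) be the largest radius on which the slope is at most ½. On any one regular surface, inf R/ℓ₀ > 0. Suppose these infima tend to 0 along a sequence of surfaces. Choose points x at which the ratio is at most twice the infimum, and rescale so that R(x) = 1.

The charts at x now have radii tending to infinity, while H and the ambient curvature tend to 0. Points y at bounded distance from x satisfy R(y) ≥ ¼. So the normal turns through a bounded hyperbolic angle along paths of bounded length, and the slopes are locally bounded away from 1.

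By interior estimates, a subsequence converges in C¹ on compact sets to an entire maximal graph. Its slope is at most ½ on the unit disc and equals ½ somewhere on the unit circle. This contradicts the Liouville property.

**The slope bound at P.** Suppose R(p)/σ → 0, and rescale in the same way. A path of length at most ¼ from p lifts to the part r < ⅓ of the chart. Comparing distances to the axis, we see that points with r ≥ ½ in a bounded part of the chart are at distance at least ¼ from P. The previous case gives charts of uniform size and slope at these points.

So the graphs subconverge, in C¹ away from the tip, to an entire maximal graph over the flat cone. Its gradient tends to 0 at the tip by Lemma 1. We reach the same contradiction. ∎

The next lemma is where the maximality of M enters the proof of the Theorem.

**Lemma 6 (collar).**

(a) *The set {y ∈ M : d(Σ,y) ≤ cσ and d(y,Σ) ≤ cσ} is compact.*

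(b) *If 0 < b ≤ min{1, dist(x,P)}, the chart at x extends to a local isometry from the box {r < cb, |τ| < cb} to M.*

*Proof.* Choose a smooth function ℓ on Σ that is comparable to min{1, σ + dist(·,P)}, is constant near each particle, and has |∇ℓ| ≤ 2. We construct a future unit timelike field V along Σ with

|⟨V,N⟩| ≤ C, |∇V| ≤ C/ℓ.

Where dist(x,P) ≥ cσ, parallel transport the normals of the chart at x to its centre. Average them with a smooth cutoff in the ambient spacelike distance, supported at distance at most cℓ(x), and normalize. For points near x the same integral can be computed in the chart at x. Differentiating under the integral then gives the bounds.

In the chart at a particle, use Ω⁻¹∂_τ instead. This field and the function r are invariant under the local holonomy, so they descend to Σ. Interpolate between the two fields where r is comparable to σ.

On 𝒞 = {(x,s) ∈ Σ × ℝ : |s| < cℓ(x)}, pull back the model metric by (x,s) ↦ exp_x(sV(x)), computed locally in the model. Up to parallel transport, the differential of this map differs from its value at s = 0 by O(|s|/ℓ). So for small c the pull-back is nondegenerate, and 𝒞 is a spacetime with particles.

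The same estimate shows that ℓ·d(s/ℓ) = ds − (s/ℓ)dℓ is timelike. The function s/ℓ: 𝒞 → (−c,c) is proper. Hence 𝒞 is globally hyperbolic with Cauchy surface Σ. By maximality, it embeds in M.

Every point outside the compact set {|s| ≤ cℓ/2} has time separation at least c·min ℓ/2 from Σ. This proves (a), with a smaller constant.

For (b), restrict to a small fixed fraction of the chart at x. There the map (y,s) ↦ exp_y(sV(y)) is a Lipschitz-small perturbation of the uniformly bi-Lipschitz map (y,s) ↦ y + sV(x). So it has an inverse on a box of the stated size. Compose this inverse with 𝒞 → M. ∎

We also need an interior estimate that depends only on sup|H|. The flat case follows from Bartnik–Simon [BaSi]. We adapt their method to both geometries.

**Lemma 7.** *There is ε₀ > 0 with the following property. Let b ≤ ε₀, and let u, u₀ be functions on {r < b} ⊂ C_{2π} with u₀(0) = 0, |∇u₀| ≤ ½ and |u − u₀| ≤ ε₀b. If the graph of u is smooth and spacelike with |H| ≤ 1/b, then |∇u| ≤ 1 − ε₀ on {r < b/2}.*

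*Proof.* Rescale so that b = 1. As ε₀ → 0 the ambient metric tends smoothly to the Minkowski metric, and o(1) refers to this limit. Choose a Killing field Z close to ∂_τ and put v = −⟨N,Z⟩. With k as in Lemma 2,

Δv = (|B|² + Ric(N,N))v − ⟨∇H,Z^⊤⟩, div Z^⊤ = −Hv,

|∇v| ≤ (k + C)v, |Z^⊤| ≤ v, |B|² = 2k² + O(k+1).

The gradient bound uses the antisymmetry of ∇Z. For a unit tangent vector e, the bivector e ∧ N is dual to a unit tangent vector, so its components are O(v).

Put w = v^{−1/2} and Y = ½Hv^{−3/2}Z^⊤. These formulas give

Δw − div Y ≤ −w|B|²/16 + Cw, with |Y| ≤ Cw. (5)

Fix a point x₀ of the graph over {r < ½}, and let ρ be the ambient spacelike distance from x₀. With R = 1/10, the set {ρ ≤ R} is compact in the graph, because u is close to u₀. On this set,

|∇ρ|² = 1 + N(ρ)² ≥ 1, Δρ ≤ (1/ρ + C)|∇ρ|².

For a large constant C₁, solve

Φ″ + (1/ρ + C₁)Φ′ − C₁Φ = 1 on (0,R], Φ(R) = Φ′(R) = 0.

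Then Φ > 0 and Φ′ < 0 on (0,R), and ρΦ′ has a finite limit at 0. The function φ = Φ(ρ) satisfies Δφ − C|∇φ| − Cφ ≥ 1 on {0 < ρ < R}. Multiplying (5) by φ and applying Green's formula gives

∫_{ρ<R} (w + φw|B|²/16) dA ≤ Cw(x₀).

In coordinates, dA is comparable to dx/v, and |B| ≥ cv(|D²u| − o(1)). So on the coordinate disc D′ of radius R/4 about x₀,

∫_{D′} (v^{−3/2} + |D²u|²) dx ≤ Cw(x₀) + o(1).

If the slope at x₀ exceeded 1 − ε₀, the right side would be o(1). By Poincaré's inequality, Du would then be L²-close on D′ to a constant unit vector. But its mean has norm at most ½ + o(1), since |u − u₀| ≤ ε₀. This is a contradiction. ∎

## 5. Continuation or collision

**Proposition 8.** *Let Σ_k be regular Cauchy surfaces with uniformly bounded H. Suppose gap(Σ_k,Σ_m) → 0 as k,m → ∞, and σ_k = σ(Σ_k) → 0. Then a subsequence carries a collision with zero spin. Moreover, for some particle, its intersection with Σ_k has no limit in M.*

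*Proof.* Pass to a subsequence on which σ_k is realized by points p_k, q_k on two fixed particles. Put

ε_k = sup_{m≥k} gap(Σ_k,Σ_m), s_k = (ε_k + σ_k)^{1/2}.

Let D_k be the disc given by Lemma 4 for p_k and s_k. It contains q_k. We may assume that all the D_k meet the same particles.

**The isotopy class stabilizes.** Fix a large k. For m > k, let Π: Σ_k → Σ_m be the identification along the timelike flow.

At each x ∈ ∂D_k, Lemma 6(b) gives a box of size b = cs_k. In it, Σ_k is a graph u_k of slope at most ½. The preimage of Σ_m is a graph u_m with |u_m − u_k| ≤ 2ε_k. Since ε_k/s_k → 0, Lemma 7 bounds the slope of u_m by 1 − ε₀ on {r < b/2}.

The flow line through x is causal, so it meets this graph at r ≤ 4ε_k. The box contains no singular point. Hence, in Σ_m,

dist(Π(∂D_k), P) ≥ c′s_k,

with c′ independent of m.

For large m, the disc D_m ⊂ Ball(p_m, As_m) therefore misses Π(∂D_k). It contains p_m, so it lies inside Π(D_k). The two discs meet the same particles, so they are isotopic relative to P. This gives a collision.

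**The spin vanishes.** The curve ∂D_m is covered by a chain of boundedly many charts of radius cs_m and slope at most ½. In the first chart, its holonomy therefore lies in a fixed compact set of isometries and moves the origin by O(s_m). A subsequence of these holonomies converges to an isometry fixing the origin. They are all conjugate, so their common spin is zero.

**A particle ends.** A shortest path from p_k to q_k is also covered by boundedly many charts from Lemma 5. Its coordinate length in the rest frame at p_k is thus O(σ_k). If p_k converged in M, this path would eventually stay in a model neighbourhood of the limit that contains no other particle. This is absurd. ∎

We now prescribe H = f_λ := λF(T) for two choices of F.

- **Family A.** F is smooth and nondecreasing, F(t) = t for |t| ≤ ¾, and F(t) = ±1 for ±t ≥ 1.
- **Family B.** F = 1.

If κ = 0, the parameter interval Λ is (0,∞). If κ = −1, it is [0,∞) for family A and ℝ for family B.

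**Proposition 9.** *For either family and each λ ∈ Λ, at most one regular Cauchy surface has H = f_λ. Suppose M has no collision and a solution exists for one λ ∈ Λ. Then a solution exists for every λ ∈ Λ, and it depends continuously on λ with respect to gap.*

*Proof.* Let λ, λ′ range over a compact subinterval of Λ.

**An estimate.** Let Σ, Σ′ be regular. Suppose that H ≤ f_λ at points of Σ in the past of Σ′, and H′ ≥ f_{λ′} at points of Σ′ in the future of Σ. We claim that

δ₁ := min{1, d(Σ,Σ′)} ≤ C|λ − λ′|. (6)

Assume δ₁ > 0 and take x, y from Lemma 3. Then (4) holds with H(x) replaced by a = f_λ(x), and H′(y) replaced by a′ = f_{λ′}(y). Also

a′ − a ≥ λ[F(T(y)) − F(T(x))] − |λ − λ′|,

and the first term on the right is nonnegative. There are three cases.

- If κ = −1, take α = 1 in (4). This gives a′ − a ≤ −2δ₁.
- If κ = 0 and |F(T(y))| ≥ ½, then |a′| is bounded below. Take α = 1 + ca′δ₁ with c small. This gives a′ − a ≤ −c′δ₁.
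- Otherwise we are in family A with |T(y)| < ½. On the compact slab {|T| ≤ 1}, T increases at a definite rate with respect to proper time. So F(T(y)) − F(T(x)) ≥ cδ₁, while α = 1 gives a′ − a ≤ 0.

Each case proves (6). Uniqueness and continuity follow.

**A step of definite size.** Let Σ be the solution for λ. The compact set of Lemma 6(a) lies in some slab {|T| ≤ R}. Choose a smooth function f of T such that

f = f_{λ′} for |T| ≤ R, f ≥ f_{λ′} for T ≥ R, f ≤ f_{λ′} for T ≤ −R,

and such that the levels T = ±(R+1) are barriers. Lemma 2 gives a regular surface Σ′ with H′ = f.

Estimate (6) applies to this pair in both orders. Hence, if |λ′ − λ| ≤ cσ(Σ), the surface Σ′ lies in the compact set of Lemma 6(a). It then solves H = f_{λ′}.

So the set of solvable parameters is open in Λ. If it is not all of Λ, there are solvable λ_k converging to an unsolvable λ* ∈ Λ. The size of the step forces σ(Σ_k) → 0 for the corresponding solutions. By (6) and Proposition 8, M has a collision. ∎

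## 6. Proof of the Theorem

The flat case needs one more lemma. Part (b) uses convexity of the time separation, an idea used for smooth spacetimes by Ehrlich and Galloway and by Galloway and Ling [GL].

**Lemma 10.** *Let κ = 0.*

(a) *Every regular Cauchy surface satisfies Area(Σ) ≤ C(1 + gap(Σ,S₀))², where C depends only on S₀.*

(b) *Suppose d(S₀,q_k) → ∞. Then every compact subset of M lies in I⁻(q_k) for large k, and M is future complete.*

*Proof.* (a) Each point of Σ∖P is joined to S₀ by a curve realizing its separation from S₀. By the first variation, the foot of this curve is off P and the curve is a normal geodesic. Each normal geodesic meets Σ at most once.

So Σ∖P is the image of an open subset of S₀ under a smooth map x ↦ exp_x(s(x)N), with |s| ≤ gap(Σ,S₀). The pulled-back metric is −ds² + |(1 + sB₀)·|², where B₀ is the shape operator of S₀. It is bounded, since S₀ is horizontal near P. This proves (a).

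(b) Put L_k = d(S₀,q_k) and b_k = L_k − d(·,q_k)²/L_k. On I⁺(S₀) we have b_k ≥ 0.

Work in Minkowski coordinates (t,x) on a small ball in the connected open set U = I⁺(S₀)∖P. Maximal segments avoid P in their interiors. So at each point, d(·,q_k)² is touched from below either by 0 or by a function (t−t₀)² − |x−x₀|². It follows that b_k − |x|²/L_k is concave. It also follows that b_k is concave along causal geodesics, and by continuity along particles.

Nonnegative concave functions on a ball satisfy a Harnack inequality on the half ball. Therefore a bound for b_k at one point of U gives a bound on each compact subset of U.

A maximal curve from S₀ to q_k crosses {T = 1} at a point where b_k ≤ 2d(S₀,{T = 1}). The level {T = 1} is covered by the futures of finitely many points of U, and b_k does not increase towards the past. So b_k is uniformly bounded at one of these points, hence on compact subsets of U. Every compact subset of M lies in the past of finitely many points of U, so b_k is uniformly bounded above on it. Since L_k → ∞, it lies in I⁻(q_k) for large k.

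Finally, let γ: [0,l) → M be a future causal geodesic or a particle, affinely parametrized, with l < ∞ and no future endpoint. Then T → ∞ along γ, and we may assume γ ⊂ I⁺(S₀). Concavity and nonnegativity give b_k ∘ γ ≤ 2b_k(γ(l/2)) ≤ C on [l/2,l). So γ ⊂ I⁻(q_k) for large k. This contradicts T → ∞. ∎

**If there is no collision, then (I) holds.** In family A with λ large, the levels T = ±1 are barriers. By Lemma 2 and Proposition 9, family A is solvable on all of Λ.

If κ = −1, the value λ = 0 gives a maximal surface.

If κ = 0, the areas tend to infinity as λ → 0, by (2). By Lemma 10(a), after reversing time if necessary, a sequence of these surfaces contains points q_k with d(S₀,q_k) → ∞. By Lemma 10(b), M is future complete and {T = 1} ⊂ I⁻(q_k) for large k. The surface through q_k is connected and achronal, so it lies in {T > 1}. It therefore has constant positive mean curvature.

In both cases, Proposition 9 for family B now gives all the surfaces Σ_λ and their uniqueness.

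Let λ′ > λ. Push Σ_{λ′} slightly to the future along a timelike field equal to ∂_τ near P. By (3), it remains regular with H > λ. By Lemma 3, it lies in J⁻(Σ_λ). Hence Σ_{λ′} ⊂ I⁻(Σ_λ).

Fix x ∈ M. Comparison with a level of T in the past of x shows that x ∈ I⁺(Σ_λ) for large λ. Near the other end of Λ we have x ∈ I⁻(Σ_λ). For κ = −1 this follows from the symmetric comparison. For κ = 0 it follows from (2), Lemma 10 and the ordering just proved.

Both conditions are open in λ, by continuity with respect to gap. So x lies on exactly one Σ_λ. The resulting function λ on M is continuous because the sets I^±(Σ_λ) are open. This proves (I).

**Properties of a collision.** For large k, the disc D_k lies in a ball of radius s₀ about a particle. Its mass is at most 2π by Lemma 4. Proposition 8 gives a collision with zero spin.

**The alternatives are exclusive.** Suppose that (I) holds and that Σ_k is a collision with |H| ≤ H₀. By Lemma 3, each Σ_k lies to the future of the CMC surface with λ = H₀+1. In AdS it also lies to the past of the one with λ = −H₀−1. In the flat case the particles are future complete.

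The proper time at which a given particle meets Σ_k converges. In either geometry, the intersection point therefore converges in M. This contradicts Proposition 8. ∎

In the flat case, only one time orientation can satisfy (I). Indeed, by Lemma 3, a surface with H < 0 would lie to the future of every Σ_λ.

## 7. Proofs of the corollaries

### Corollary A

The hypothesis says that m_i + m_j > 2π for all i ≠ j, so there is no collision. The rest is the reduction of [Mo, KS, CT]. We check it because one angle may exceed π.

Take the surface with H = 2 if κ = 0, or H = 0 if κ = −1. Its traceless second fundamental form is Re q, where q is a quadratic differential holomorphic off P. If ±μ are the eigenvalues of the traceless part of B, the Gauss equation reads K = −1 + μ².

Near a particle, put a = θ/2π. By (1), the Beltrami coefficient of the induced metric I, in a conformal coordinate of the cone, is Hölder continuous and vanishes at the tip. So in an isothermal coordinate z we have I = e^{2w}|z|^{2a−2}|dz|², with w continuous. Thus q = O(|z|^{aβ+a−2})dz², and q has at most a simple pole.

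The marked conformal structure and q define a point of T*𝒯_{g,n}. We show that every such point comes from exactly one spacetime.

Let h₀ be the conformal hyperbolic metric with angles θ_i [Tr]. For I = e^{2φ}h₀, the Gauss equation is

Δ₀φ = e^{2φ} − 1 − Qe^{−2φ}, where Q = −det_{h₀}(Re q) ≥ 0.

Since 0 < a < 1, the measures dA₀ and Q dA₀ have densities in L^p, for some p > 1, in the coordinate z. The function 0 is a subsolution. Let Q̄ be the mean of Q and solve Δ₀ψ = Q̄ − Q. Then ψ is bounded, and ψ plus a large constant is a supersolution. So a bounded solution exists, and it is Hölder continuous. It is unique because the right side increases with φ.

The pair (I,B) satisfies the Gauss–Codazzi equations, so it defines an equivariant spacelike immersion of the universal cover of the punctured surface. Near a puncture, scaled elliptic estimates give r|∇φ| + r|B| = O(r^β) for some β > 0. In the polar frame, the radial coefficient of the frame equation is therefore integrable. The angular coefficient tends to the generator of rotations.

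So the position and normal converge at the puncture, and the holonomy is the rotation by θ about the limiting normal geodesic. The end maps to X_θ. Its projection to C_θ is a local diffeomorphism of degree one, asymptotic to an isometry at the tip. The end is thus a graph with slope tending to 0, and it is regular by Lemma 1.

Thicken this surface and take the maximal extension. By maximality, this is the only marked spacetime with the given data. ∎

### Corollary B

Use the same surface. Now a < ½, so μ = O(|z|^{1−2a}) tends to 0 at the particles. Where μ > 0,

Δ log μ = 2K = 2(μ² − 1).

The maximum principle gives μ ≤ 1, and the strong maximum principle gives max μ < 1. If κ = 0, the principal curvatures are 1 ± μ, and we are done.

If κ = −1, consider the metric

−ds² + |(cos s + (sin s)B)·|² on Σ × (−s₁,s₁).

It is nondegenerate for some s₁ > π/4. Near a particle it is the pull-back by the normal exponential map in X_θ, which is a homeomorphism near the axis because B → 0. So it defines a globally hyperbolic spacetime with particles, and this embeds in M by maximality.

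The level s = −π/4 is orthogonal to the particles. Its principal curvatures are (1+μ)/(1−μ) and (1−μ)/(1+μ). ∎

### Corollary C

Let ℛ₀ be the set of representations of the fundamental group of the punctured surface into G that send the i-th meridian to a rotation by θ_i and fix no nonzero vector of ℝ^{2,1}.

We use the standard fact (cf. [Go]) that the map

(A_j, B_j, C_i) ↦ ∏[A_j,B_j] ∏C_i,

with each C_i in a fixed conjugacy class, is a submersion wherever its arguments have no common nonzero fixed vector. Thus ℛ₀ is an analytic manifold of dimension 6g − 3 + 2n. Put ℛ = Tℛ₀ if κ = 0, and ℛ = ℛ₀ × ℛ₀ if κ = −1.

**The holonomy lies in ℛ.** A fixed vector would be timelike, since a meridian fixes it.

In the flat case it would give a parallel unit field V tangent to the particles. Then I + ⟨V,·⟩² would be a flat metric on S₀ with angles θ_i, contradicting χ_θ < 0.

In AdS, a vector fixed by one factor would give a unit timelike Killing field V, locally left- or right-invariant on G. Then dV^♭ is a nonzero constant multiple of ι_V vol, so its integral over S₀ is nonzero. Since V is bounded near P, this contradicts Stokes' theorem.

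**Zero spin is exceptional.** Let D be a disc containing k ≥ 2 particles of total mass at most 2π. There are countably many such discs up to isotopy. It suffices to show that ρ ↦ tr ρ(∂D) is not constant on any open subset of ℛ₀. The spin of ∂D then vanishes only on a nowhere dense analytic subset of ℛ.

Consider the representations whose restriction to S∖D fixes a nonzero vector. We claim they depend on at most 2k + 2g parameters. The rotations in D contribute 2k. If their product is nontrivial, it determines the fixed line. If it is trivial, one rotation is determined by the others, which offsets the two parameters of the line. The line determines the remaining meridians, and each of the 2g handle generators lies in a one-dimensional stabilizer.

Since χ_θ < 0, either g ≥ 1 or n − k ≥ 2. Hence 2k + 2g < 6g − 3 + 2n. So every open subset of ℛ₀ contains a representation whose restriction to S∖D fixes no nonzero vector. Near it, by the submersion property, the k rotations in D can be varied freely.

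The trace of their product is an analytic function on (ℍ²)^k. It is unbounded: put k − 1 centres at one point, which gives a nontrivial rotation, and move the last centre to infinity. So it is nowhere locally constant. ∎
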